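\documentclass[11pt]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{{\mathcal H}^1}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title[The second term in planar optimal location]{The second term in the asymptotics of the planar optimal location problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the placement of $k$ points in a planar polygon that minimizes the integral of the $p$-th power of the distance to the nearest point. The leading term of the minimal cost as $k\to\infty$ is given by the regular hexagon. We prove that, for every polygon and every $p>0$, the cost has a second term, of relative order $k^{-1/2}$, whose coefficient is the least surface energy of a polycrystal filling the polygon. This coefficient is at least a positive universal constant times the perimeter. Equality holds for equilateral triangles and regular hexagons, where optimal configurations become single crystals in the limit.
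\end{abstract}
\maketitle

\section{Introduction}

Suppose that demand is spread uniformly over a region $\Omega\subset\R^2$ and that each customer travels to the nearest facility. Fix $p>0$. If the facilities form the set $\Sigma$, the total transportation cost is
\[
F(\Sigma):=\int_\Omega\dist(y,\Sigma)^p\,dy .
\]

\begin{problem}\label{pb}
Find $m_k(\Omega):=\min\{F(\Sigma):\Sigma\subset\R^2,\ \#\Sigma\le k\}$ and describe the minimizers $\Sigma_k$.
\end{problem}

For $p=1$ this is the continuous $k$-median, or Fermat--Weber, problem, and for $p=2$ it is the basic problem of quantization. Its first order asymptotics are well understood, for general measures and in every dimension \cite{GL,BJM}. Buttazzo, Santambrogio and Stepanov \cite{BSS} extended them to signed measures. All these results reduce the question to one constant, defined through the uniform measure on a cube. In the plane, by L.~Fejes T\'oth's moment theorem \cite{FT} (see also \cite{Ne,MB}), the constant is
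\[
\theta:=\int_H|y|^p\,dy,
\]
where $H$ is the regular hexagon of unit area centered at the origin.

The first order theory sees neither the shape of $\Omega$ nor the arrangement of the facilities at large scales. A honeycomb does not fit the boundary, and the cost of the misfit may depend on its orientation. It may then pay to use several differently oriented honeycombs, to stretch them, or to turn them gradually by inserting pentagons and heptagons. All these choices have the same leading cost. This leaves the following question.
\begin{itemize}
\item[] Does $m_k(\Omega)$ have a second asymptotic term, and which patterns does it select?
\end{itemize}

For convex polygons with at most six sides, the moment theorem and an obvious competitor place the relative remainder between $0$ and $Ck^{-1/2}$. The extension of the moment theorem to all convex sets was announced in \cite{GFT2}, and the case $p=2$ is proved in \cite{BC}. The stability theorems of G.~Fejes T\'oth \cite{GFT1} and Gruber \cite{Gr1} show that most cells of a minimizer are nearly regular hexagons, and \cite{BPT} gives a quantitative version for a related model. These statements are local and do not compare the orientations of distant cells. To our knowledge, a second term was not known to exist for any polygon, including the square. For the present state of the problem in three dimensions we refer to \cite{AI}.

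In this paper we answer the question for all polygons. Theorem~\ref{th} states that
\begin{equation}\label{main}
m_k(\Omega)=\theta\,|\Omega|\Big(\frac{|\Omega|}k\Big)^{p/2}
+\gamma(\Omega)\Big(\frac{|\Omega|}k\Big)^{(p+1)/2}+o\big(k^{-(p+1)/2}\big).
\end{equation}
Here $\gamma(\Omega)$ is the infimum, over partitions of $\Omega$ into grains of constant orientation, of a grain boundary energy plus a wall energy. We deduce the sharp inequality $\gamma(\Omega)\ge\sigma\Per\Omega$, with $\sigma>0$ depending only on $p$. Equality holds when the sides of $\Omega$ are parallel to those of an equilateral triangle (Corollary~\ref{co1}). In such polygons minimizers have, in the limit, a single orientation throughout the domain. In a general polygon their orientation converges, along subsequences, to a function that changes only by jumps (Corollary~\ref{co2}).

The closest results come from materials science. Friedrich, Kreutz and Schmidt \cite{FKS} derived a polycrystal energy for sticky discs, which cannot deform elastically. For a continuum model with elasticity and dislocations, Lauteri and Luckhaus \cite{LL} proved that limiting rotations change only by jumps, and Fortuna, Garroni and Spadaro \cite{FGS} found the $\Gamma$-limit. From \cite{LL} we borrow the idea of bounding the variation of the orientation by the geometric mean of the elastic energy and the number of clusters of defects. In Problem~\ref{pb} no reference lattice is given, all kinds of defects may occur, and the boundary must be treated as well. We therefore give a direct proof, which relies only on the rigidity estimate of Friesecke, James and M\"uller and on the standard theory of $BV$ functions. The sixfold symmetry of the honeycomb lets us avoid sharp estimates for low angle grain boundaries.

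We should also say what is not done here. We do not compute $\sigma$, and we do not treat curved boundaries, nonuniform or signed measures, or higher dimensions, where even the leading constant is unknown.

The plan is as follows. Section~\ref{s2} fixes the notation. Section~\ref{s3} writes the excess cost as a sum of local energies, and Section~\ref{s4} proves compactness of the orientation. Section~\ref{s5} states the main theorem and derives its consequences, and Section~\ref{s6} proves it. The Appendix contains the form of the moment inequality that we use.

\section{Notation}\label{s2}

We identify $\R^2$ with $\mathbb C$ and write $\Sone$ for the unit circle, $B_r(x)$ for an open disc, $B_r:=B_r(0)$, $|A|$ for area, and $(A)_r$ for the open $r$-neighborhood of $A$. A \emph{polygon} is a bounded connected open set whose boundary consists of finitely many disjoint simple closed polygonal curves. Constants $C,c>0$ depend only on $p$, unless a subscript indicates otherwise.

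Let $\Lambda$ be the triangular lattice of unit density with a shortest vector on the real axis. A \emph{crystal} is a set $e^{i\vartheta}\Lambda+b$, and its \emph{orientation} is $e^{6i\vartheta}\in\Sone$. For a discrete set $X$ and $x\in X$, let $V_x$ be the Voronoi cell of $x$ in the plane. The \emph{orientation field} $u_X$ equals $e^{6i\vartheta}$ on $V_x$, where $\vartheta$ is the direction from $x$ to a nearest other point of $X$. Ties are broken arbitrarily.

For $BV$ functions we follow \cite{AFP}: $J_u$ is the jump set, $u^\pm$ are the traces on it, and $\nu_u$ is its normal. We call $u$ a \emph{pure jump function} if the absolutely continuous and Cantor parts of $Du$ vanish. The sum of these two parts is the \emph{diffuse part}.

We use the following consequence of \cite[Theorem~3.1]{FJM} and the Poincar\'e inequality. If $A$ is a bounded connected Lipschitz domain and $\zeta\in H^1(A;\R^2)$, there is an orientation preserving isometry $M$ with
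\begin{equation}\label{fjm}
\|\nabla\zeta-\nabla M\|_{L^2(A)}+\frac{\|\zeta-M\|_{L^2(A)}}{\diam A}
\le C_A\|\dist(\nabla\zeta,SO(2))\|_{L^2(A)} .
\end{equation}
The constant $C_A$ is the same for similar domains.

\section{The energy of a cell}\label{s3}

Put $a:=(1+p/2)\theta$ and $\lambda:=p\theta/2$. For a finite set $X$ and $L>0$ let
\[
\EE_L(X):=\int_{L\Omega}\big(\dist(y,X)^p-a\big)\,dy+\lambda\,\#X .
\]
If $L=\sqrt{k/|\Omega|}$, then
\begin{equation}\label{scale}
L^{p+2}F(\Sigma)=\theta k+\EE_L(L\Sigma)+\lambda(k-\#\Sigma).
\end{equation}
A minimizer has exactly $k$ points, so \eqref{main} says that $\EE_L(L\Sigma_k)/L\to\gamma(\Omega)$.

Let $D$ be the plane, a closed half-plane, or $L\bar\Omega$. A set $X\subset D$ is \emph{admissible in $D$} if its points are at mutual distance at least $\varrho$ and $\dist(\cdot,X)\le R$ on $D$. The constants $\varrho\le1/2$ and $R\ge2$ are fixed by the next lemma, a variant of a known fact \cite{Gr2}. Every $\varrho$-separated subset of $D$ can be \emph{completed} to an admissible set by successively adding points of $D$ at distance more than $R$ from those already present.

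\begin{lemma}\label{delone}
There are $\varrho,R$, depending only on $p$, with the following property. For large $k$ and $L=\sqrt{k/|\Omega|}$, the set $L\Sigma_k$ becomes admissible in $L\bar\Omega$ after a modification within distance $C_\Omega$ of the corners. This changes $\EE_L$ by at most $C_\Omega$.
\end{lemma}

\begin{proof}
Write $X=L\Sigma_k$, $D=L\bar\Omega$ and $d=\dist(\cdot,X)$, so that $\#X=|D|=k$. Comparison with a square grid gives $\int_Dd^p\le Ck$. Hence $d\le C_1$ on half of $D$, and at least $ck$ points of $X$ lie within $C_1$ of $D$. For a large $C_2$, fewer than half of these have no other point within $C_2$, by an area count. Also, fewer than half have $\int_{V_x\cap D}(1+d^p)>C_2$. So some point can be deleted at cost at most $C$.

Reinserting it at $y\in D$ with $d(y)\ge2$ gains at least $((d(y)-1)^p-1)\,|D\cap B_1(y)|$. By optimality, $d\le C_\Omega$ on $D$. Away from the corners, where $|D\cap B_1(y)|\ge\pi/2$, we get $d\le R$.

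The discs of radius $1/2$ about $X$ cover an area at most $\pi k/4$. Thus there is $y$ with $B_1(y)\subset D$ and $d(y)\ge1/2$, and a new point at $y$ gains at least $c$. Away from the corners, deleting a point that has another point within $\varrho$ costs at most $\pi R^2\max_{t\le R}((t+\varrho)^p-t^p)$. For small $\varrho$ this is less than $c$, so no such point exists. Near the corners the same argument gives a separation depending on $\Omega$.

Finally, every cell meets $D$ in positive area, so a point outside $D$ and away from the corners could be improved by projecting it onto the nearby side. It remains to delete the points near the corners and to complete the set.
\end{proof}

Let $\kappa>0$ be the constant of Lemma~\ref{edge}. For $X$ admissible in $D$ and $x\in X$, define
\[
e(x):=\int_{V_x\cap D}\big(|y-x|^p-a\big)\,dy+\lambda
+\frac{3\kappa}\pi\sum_q\Big(\phi_{x,q}-\frac{2\pi}{n_q}\Big).
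\]
The sum runs over the vertices $q$ of $V_x$ that lie in $D$. Here $\phi_{x,q}$ is the angle of $V_x$ at $q$, and $n_q\ge3$ is the number of cells meeting at $q$. The angles at $q$ add up to $2\pi$, so for $D=L\bar\Omega$
\begin{equation}\label{sum}
\EE_L(X)=\sum_{x\in X}e(x).
\end{equation}
We call $x$ \emph{interior} if $\dist(x,\partial D)>R$. In that case $V_x\subset\bar B_R(x)\subset D$.

\begin{lemma}\label{local}
There is $\eta_0>0$ such that the following hold.
\begin{itemize}
\item[(i)] $|e(x)|\le C$, and $e(x)$ depends only on $X$ and $D$ inside $\bar B_{2R}(x)$.
\item[(ii)] If $x$ is interior, then $e(x)\ge0$. If also $e(x)\le\eta_0$, then $V_x$ is a hexagon with $n_q=3$ at all vertices, and the six neighbors of $x$ are within $C\sqrt{e(x)}$ of its six neighbors in some crystal containing $x$.
\item[(iii)] If $x$ is interior and, in $B_{3R}(x)$, the set $X$ is obtained from a crystal by displacements of size at most $t\le\eta_0$, then $e(x)\le Ct^2$.
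\end{itemize}
\end{lemma}

\begin{proof}
Claim (i) follows from admissibility. If $x$ is interior and $V_x$ has $m$ sides, its angles add up to $(m-2)\pi$. By \eqref{cell},
\[
e(x)=\sum_{I\text{ side of }V_x-x}\Psi(I)+6\kappa\sum_q\Big(\frac13-\frac1{n_q}\Big).
\]
The sides lie in $\bar B_R$, on lines at distance at least $\varrho/2$ from the origin. Such segments, including the degenerate ones, form a compact family. By Lemma~\ref{edge}, on this family $\Psi(I)$ is comparable to the squared distance from $I$ to the set of sides of rotated copies of $H$. This gives (ii), since the neighbors of $x$ are its reflections in the sides of $V_x$. In (iii), for small $\eta_0$, the cell is a hexagon with all $n_q=3$ whose vertices have moved by $O(t)$, and the same formula applies.
\end{proof}

An interior point with $e(x)>\eta_0$ is called a \emph{defect}.

We often join admissible sets along segments by a \emph{cut}. This means that we keep each set on its own side, delete the points within $\varrho$ of the segments, and complete. Only points within $5R$ of the cut are new or have a changed energy. Hence a cut along a segment of length $l$ costs at most $C(l+1)$.

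\section{Limit orientation}\label{s4}

Let $L_j\to\infty$ and let $X_j$ be admissible in $L_j\bar\Omega$, with $\sup_j\EE_{L_j}(X_j)/L_j<\infty$. Set
\[
u_j(y):=u_{X_j}(L_jy),\qquad \mu_j:=\frac1{L_j}\sum_{x\in X_j}e(x)\,\delta_{x/L_j}.
\]
Only $O(L_j)$ points are not interior, so the total variations $|\mu_j|$ are bounded. Along a subsequence, both $|\mu_j|$ and $\mu_j$ converge weakly$^*$ on $\bar\Omega$. The limit $\mu$ of $\mu_j$ satisfies
\begin{equation}\label{mu}
\mu\ge-C\,\HH\res\partial\Omega,\qquad \mu(\bar\Omega)=\lim_j\EE_{L_j}(X_j)/L_j .
\end{equation}

\begin{proposition}\label{compact}
Along a further subsequence, $u_j\to u$ in $L^1(\Omega)$, where $u\in BV(\Omega;\Sone)$ is a pure jump function and $|Du|(\Omega)\le C\mu(\Omega)$.
\end{proposition}

The proof uses the farthest point ordering of a finite set $Z$. Choose $z_1$ arbitrarily, let $z_i$ be a point farthest from $\{z_1,\dots,z_{i-1}\}$, and call this distance $t(z_i)$, with $t(z_1)=\infty$. The set $Z^r:=\{z:t(z)\ge r\}$ is $r$-separated, and every point of $Z$ is at distance less than $r$ from it. Of two distinct points at distance $d$, the later one has $t\le d$.

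\begin{proof}
Fix smooth open sets $U\Subset U'\Subset\Omega$ and drop the index $j$. Let $E$ be the energy of the points in $LU'$, and let $Z_0$ be the set of defects in $LU'$. Then $\#Z_0\le CE$ and $\limsup E/L\le\mu(\Omega)$. All maps below are needed only within distance $o(L)$ of $LU$.

If $x$ is not a defect, the six Delaunay triangles at $x$ are nearly equilateral, and the interior of their union contains $V_x$. Map them piecewise affinely, preserving orientation, onto the six triangles at a point of $\Lambda$. We call such maps \emph{charts}. Overlapping charts differ by an orientation preserving symmetry of $\Lambda$. So they continue to a single map $\zeta$ on any simply connected region at distance more than $R$ from the defects.

For a matrix $A$ whose nearest rotation is unique and has angle $-\vartheta$, put $\Theta(A):=e^{6i\vartheta}$. For other matrices put $\Theta(A):=1$. Then $|\Theta(A)-\Theta(Q)|\le C|A-Q|$ for every rotation $Q$. The functions $\Theta(\nabla\zeta)$ and $\dist(\nabla\zeta,SO(2))$ do not depend on the chart, and by Lemma~\ref{local}
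\begin{equation}\label{strain}
\dist(\nabla\zeta,SO(2))+|\Theta(\nabla\zeta)-u_X|\le C\sqrt{e(x)}\quad\text{on }V_x .
\end{equation}

\emph{Step 1: most clusters of defects can be removed.}
Fix an integer $N\ge1$. For $r=100^iR$, $1\le i\le N$, the intervals $[r,10r]$ are disjoint. So one of these values of $r$ satisfies
\begin{equation}\label{pigeon}
\#\{z\in Z_0:r\le t(z)\le10r\}
+\sum_{\substack{x\in X\cap LU'\\ r\le\dist(x,Z_0)\le10r}}e(x)\le \frac{CE}N .
\end{equation}
Call $z\in Z_0^r$ \emph{isolated} if no other point of $Z_0^r$ is within $10r$. For such $z$ let $E_z$ be the energy of the points $x\in LU'$ with $2r\le|x-z|\le8r$. These points occur in the sum in \eqref{pigeon}, each for boundedly many $z$. Call an isolated $z$ \emph{removable} if $E_z\le\eta_1$, where $\eta_1$ is a small constant. Let $Z$ be the set of points of $Z_0^r$ that are not removable. Each nonisolated point lies within $10r$ of a point counted in \eqref{pigeon}, and $Z_0^r$ is $r$-separated. Therefore
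\begin{equation}\label{few}
\#Z\le CE/N .
\end{equation}

Let $z$ be removable. Cover the annulus $3r<|y-z|<4r$ by two sectors of opening $3\pi/2$ that overlap in two quarters. Choose charts $\zeta_1,\zeta_2$ on the sectors that agree on one quarter. On the other, $\zeta_2=G\circ\zeta_1$ for a symmetry $G$ of $\Lambda$. By \eqref{strain}, the isometries given by \eqref{fjm} satisfy
\[
|M_1-M_2|+|G\circ M_1-M_2|\le C\sqrt{E_z}\quad\text{on }B_{4r}(z).
\]
So $G$ moves every point of a disc of radius $4r$ by at most $C\sqrt{\eta_1}$. A nontrivial $G$ is a translation of length at least $1$ or a rotation by at least $\pi/3$. Thus $G$ is the identity if $\eta_1$ is small, and there is a single chart $\zeta$ on the annulus.

Replace $\zeta$ in $B_{4r}(z)$ by $\chi\zeta+(1-\chi)M_1$, where $\chi$ vanishes on $B_{3r}(z)$, equals $1$ near $\partial B_{4r}(z)$, and $|\nabla\chi|\le C/r$. The new map has $\int_{B_{4r}(z)}\dist^2(\nabla\zeta,SO(2))\le CE_z$. Doing this for all removable $z$ gives charts everywhere outside $\bigcup_{z\in Z}B_{2r}(z)$, with
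\begin{equation}\label{elastic}
\int\dist^2(\nabla\zeta,SO(2))\le CE .
\end{equation}
Put $w:=\Theta(\nabla\zeta)$ there, and $w:=1$ in the discs $B_{2r}(z)$, $z\in Z$. By \eqref{strain},
\begin{equation}\label{wu}
\|w-u_X\|_{L^1}\le C_NE+C_\Omega L\sqrt E=o(L^2).
\end{equation}

\emph{Step 2: a local length scale.}
Fix $K\ge1000$, let $S:=L^{3/4}$, and call a disc $B_\rho(c)$ \emph{simple} if $\rho\le S$ and $Z\cap B_\rho(c)\subset B_{\rho/K}(c)$. Define
\[
s(y):=\sup\{\rho-|y-c|:B_\rho(c)\text{ is simple}\}.
\]
This function is positive and $1$-Lipschitz, and $\min\{\dist(y,Z),S\}\le s(y)\le S$. We claim that
\begin{gather}
Z\cap B_{s(y)/2}(y)\text{ lies in a disc of radius }2s(y)/K,\label{hole}\\
\int_{(LU)_S}s^{-2}\le C_K\#Z+C_\Omega L^{1/2}.\label{count}
\end{gather}
Write $s=s(y)$. Some simple disc $B_\rho(c)$ contains $B_{s/2}(y)$. If $Z$ meets $B_{s/2}(y)$, then $\rho\le s+|y-c|\le 3s/2+\rho/K$. Hence $\rho\le2s$, which proves \eqref{hole}.

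In \eqref{count}, the region $s>S/3$ contributes the last term. If $s\le S/3$, there is $z\in Z$ with $|z-y|\le s$, and $B_{3s}(z)$ is not simple. So there is $z'\in Z$ with $3s/K\le|z-z'|<3s$. Use the farthest point ordering of $Z$. The points of $Z^{s/K}$ nearest to $z$ and $z'$ are distinct, at mutual distance at most $4s$, and within $5s$ of $y$. The later one, $z''$, has $s/K\le t(z'')\le4s$. Hence $s(y)^{-2}\le16\,t(z'')^{-2}$ and $|y-z''|\le5K\,t(z'')$. Each $z''$ thus contributes at most $400\pi K^2$ to the integral, which proves \eqref{count}.

\emph{Step 3: smoothing at this scale.}
Choose a maximal family of points $y_i\in LU$ such that the discs $B_{s_i/100}(y_i)$ are disjoint, where $s_i:=s(y_i)$. Since $s$ is $1$-Lipschitz, the discs $B_{s_i/40}(y_i)$ cover $LU$, and the discs $B_{s_i/2}(y_i)$ have bounded overlap. By \eqref{few} and \eqref{count}, the number of indices is at most $C_KE/N+C_\Omega L^{1/2}$. Take a partition of unity $\varphi_i$ on $LU$, supported in $B_{s_i/20}(y_i)$, with $|\nabla\varphi_i|\le C/s_i$.

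Let $c_i$ be the center of the disc in \eqref{hole} for $y=y_i$, and put
\[
P_i:=B_{s_i/4}(y_i)\setminus B_{4s_i/K}(c_i),\qquad
w_i:=\frac1{|P_i|}\int_{P_i}w,\qquad Tw:=\sum_iw_i\varphi_i .
\]
Suppose $s_i\ge2Kr$. Then the connected set $P_i$ is at distance at least $s_i/K$ from all discs $B_{2r}(z)$, $z\in Z$. Take a maximal $s_i/(4K)$-separated subset of $P_i$, and apply \eqref{fjm} on the discs of radius $s_i/K$ centered at its points. Comparing the rotations on overlapping discs gives
\[
\int_{P_i}|w-w_i|^2\le C_KE_i ,
\]
where $E_i$ is the part of the integral \eqref{elastic} over $B_{s_i/2}(y_i)$. Note that $\sum_iE_i\le CE$.

Let $O:=\{y\in LU:\dist(y,Z)>4Kr\}$. For large $L$, every $\varphi_i$ that does not vanish identically on $O$ has $s_i\ge2Kr$. If $\varphi_i$ and $\varphi_l$ are both nonzero at a point of $O$, then $|P_i\cap P_l|\ge cs_i^2$, and so $s_i|w_i-w_l|\le C_K(\sqrt{E_i}+\sqrt{E_l})$. By the Cauchy--Schwarz inequality,
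\begin{equation}\label{grad}
\int_O|\nabla Tw|\le C_K\sum_i\sqrt{E_i}\le C_K\frac E{\sqrt N}+o(L).
\end{equation}
Set $\tilde w:=1_O\,Tw$. This function is bounded by $1$, and its jump set lies in circles of total length
\begin{equation}\label{jump}
8\pi Kr\,\#Z\le C_{K,N}E .
\end{equation}
The discs $B_{4s_i/K}(c_i)$ have total area at most $C_\Omega L^2/K^2$. Moreover $|LU\setminus O|=O(L)$ and $\sum_is_i\sqrt{E_i}=O(L^{3/2})$. Hence
\begin{equation}\label{close}
\|\tilde w-w\|_{L^1(LU)}\le C_\Omega L^2/K^2+o(L^2).
\end{equation}

\emph{Step 4: passage to the limit.}
Let $\tilde w_j(y):=\tilde w(L_jy)$. For fixed $K$ and $N$ these functions are bounded in $BV(U)$, by \eqref{grad} and \eqref{jump}. By \eqref{wu} and \eqref{close}, $\limsup_j\|\tilde w_j-u_j\|_{L^1(U)}\le C_\Omega/K^2$. Since $K$ and $U$ are arbitrary and $|u_j|=1$, a subsequence of $u_j$ converges in $L^1(\Omega)$ to some $u$.

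Now fix $K=1000$. After rescaling, the linear operators $T$ are uniformly bounded in $L^1$. They converge to the identity on continuous functions, because $S/L\to0$. Hence $\tilde w_j\to u$ in $L^1(U)$ for every $N$. Taking $N=1$ gives $|Du|(U)\le C\mu(\Omega)$, and so $u\in BV(\Omega;\Sone)$ with the stated bound.

Finally, fix $\eps>0$ and restrict the functions to lines parallel to a coordinate axis. Along a subsequence, the restrictions converge in $L^1$ on almost every line. On such a line, the diffuse variation of $u$ is at most
\[
\liminf_j\Big(\int|\tilde w_j'|+\eps\,\#\{\text{jumps of }\tilde w_j\}\Big).
\]
Indeed, if this quantity is finite, then along a subsequence realizing it the jumps converge to finitely many points. Away from these points the variation is lower semicontinuous. Integrate over the lines, using Fatou's lemma and the slicing theorem \cite[Theorems~3.107 and~3.108]{AFP}. The diffuse part of $Du$ then has mass at most $(CN^{-1/2}+\eps C_N)\mu(\Omega)$ in $U$. Letting $\eps\to0$ and then $N\to\infty$ shows that it vanishes.
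\end{proof}

\section{Limiting energy}\label{s5}

We now define the two surface tensions.

\begin{definition}\label{tension}
For $\alpha,\beta,\nu\in\Sone$, the \emph{grain boundary tension} $g(\alpha,\beta,\nu)$ is the infimum of
\[
\liminf_j\frac1{2\ell_j}\sum_{x\in X_j\cap B_{\ell_j}}e(x)
\]
over all $\ell_j\to\infty$ and all $X_j$ admissible in $\R^2$ such that $u_{X_j}(\ell_j\,\cdot)$ converges in $L^1(B_1)$ to the function equal to $\alpha$ for $y\cdot\nu>0$ and to $\beta$ for $y\cdot\nu<0$.

The \emph{wall tension} $g_0(\alpha,\nu)$ is the infimum of the same quantity over sets admissible in $\{y\cdot\nu\ge0\}$ such that $u_{X_j}(\ell_j\,\cdot)\to\alpha$ in $L^1(B_1\cap\{y\cdot\nu>0\})$.
\end{definition}

Both functions depend only on $p$. Lemma~\ref{local} and a straight cut show that $0\le g\le C$ and $|g_0|\le C$. Rotating a configuration by an angle $t$ multiplies $\nu$ by $e^{it}$ and the orientations by $e^{6it}$, and leaves the energy unchanged. In particular,
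\begin{equation}\label{six}
g(\alpha,\beta,e^{i\pi/3}\nu)=g(\alpha,\beta,\nu),\qquad
g_0(\alpha,e^{i\pi/3}\nu)=g_0(\alpha,\nu).
\end{equation}

A \emph{polycrystal} in $\Omega$ is a function $v\colon\Omega\to\Sone$ that is constant on each triangle of some finite triangulation. With $\nu_\Omega$ the inner normal, its energy is
\[
\GG(v):=\int_{J_v}g(v^+,v^-,\nu_v)\,d\HH+\int_{\partial\Omega}g_0(v,\nu_\Omega)\,d\HH .
\]

\begin{theorem}\label{th}
For every polygon $\Omega$ and every $p>0$, the expansion \eqref{main} holds as $k\to\infty$, with
\[
\gamma(\Omega)=\inf\{\GG(v):v\text{ is a polycrystal in }\Omega\}.
\]
\end{theorem}

The proof is given in Section~\ref{s6}. Before turning to the consequences, we record what Definition~\ref{tension} says about the limits $u,\mu$ of Section~\ref{s4}. The argument is the blow-up method of \cite{FM}. Call a radius $r$ \emph{regular} at $x$ if the limit of $|\mu_j|$ does not charge $\partial B_r(x)$. This excludes only countably many radii.

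\begin{lemma}\label{blow}
Let $g_x:=g(u^+(x),u^-(x),\nu_u(x))$ for $x\in J_u$. For $x\in\partial\Omega$ let $g_x:=g_0(u(x),\nu_\Omega(x))$, where $u(x)$ is the trace. Then, for $\HH$-a.e.\ $x\in J_u\cup\partial\Omega$, along regular radii,
\[
\liminf_{r\to0}\frac{\mu(B_r(x))}{2r}\ge g_x .
\]
\end{lemma}

\begin{proof}
At $\HH$-a.e.\ such $x$, the functions $u(x+r\,\cdot)$ converge in $L^1$, on the unit disc or half-disc, to the limit required in Definition~\ref{tension}. Let $r_m\to0$ be regular. Choose $j=j(m)$ so large that $\ell_m:=r_mL_j\ge m$ and
\[
\|u_j-u\|_{L^1}\le r_m^2/m,\qquad |(\mu_j-\mu)(B_{r_m}(x))|\le r_m/m .
\]
Complete the sets $(X_j-L_jx)\cap B_{2\ell_m}$ in the plane or the half-plane. They are competitors in Definition~\ref{tension}.
\end{proof}

Call a polygon \emph{hexagonal} if all its sides are parallel to sides of one equilateral triangle.

\begin{corollary}\label{co1}
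The constant $\sigma:=\inf g_0$ is positive. Every polygon satisfies
\[
\sigma\Per\Omega\le\gamma(\Omega)\le C\Per\Omega,
\]
and $\gamma(\Omega)=\sigma\Per\Omega$ if $\Omega$ is hexagonal.
\end{corollary}

\begin{proof}
The lower bound follows from $g\ge0$, and the upper bound from taking $v$ constant. If $\Omega$ is hexagonal and $\nu$ is one of its inner normals, then \eqref{six} gives $\GG(\alpha)=g_0(\alpha,\nu)\Per\Omega$ for constant $\alpha$. By rotation invariance, $\inf_\alpha g_0(\alpha,\nu)=\sigma$.

It remains to show that $\gamma(\Omega)>0$ for an equilateral triangle. Let $X$ be admissible in $L\bar\Omega$. After an arbitrarily small perturbation, $X\subset L\Omega$. The cells $V_x\cap L\bar\Omega$ form a planar graph in which every vertex, except possibly the three corners, has degree at least $3$. By Euler's formula the graph has at most $3\#X$ edges. If $b$ of them lie on the boundary, the numbers $m_x$ of sides of the cells satisfy $\sum_xm_x\le6\#X-b$. Now \eqref{cell} gives
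\[
\EE_L(X)\ge\kappa\sum_x(6-m_x)\ge\kappa b\ge\frac{\kappa}{3R}\,L\Per\Omega .
\]
By Lemma~\ref{delone} and \eqref{scale}, $\gamma(\Omega)>0$.
\end{proof}

\begin{corollary}\label{co2}
For any minimizers $\Sigma_k$ of Problem~\ref{pb}, the fields $u_{\Sigma_k}$ are precompact in $L^1(\Omega)$, and every limit is a pure jump function in $BV(\Omega;\Sone)$. If $\Omega$ is hexagonal, every limit is constant, and each compact subset of $\Omega$ meets only $o(\sqrt k)$ Voronoi cells that are not hexagons.
\end{corollary}

\begin{proof}
The first claim follows from Lemma~\ref{delone}, Theorem~\ref{th} and Proposition~\ref{compact}. If $\Omega$ is hexagonal, then $\mu(\bar\Omega)=\sigma\Per\Omega$ for every limit $\mu$. By Lemma~\ref{blow}, the density of $\mu$ with respect to $\HH\res\partial\Omega$ is at least $\sigma$. By \eqref{mu}, the remaining part of $\mu$ is nonnegative. Hence $\mu(\Omega)=0$, and $u$ is constant by Proposition~\ref{compact}. The last claim follows because an interior point whose cell is not a hexagon has $e(x)>\eta_0$.
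\end{proof}

\section{Proof of Theorem~\ref{th}}\label{s6}

\subsection{The $\limsup$ inequality}

We first show that an almost perfect configuration can be joined cheaply to \emph{any} crystal of nearly the same orientation. A \emph{block} is a rectangle of width $W^2$ and height $W$, with $W$ large.

\begin{lemma}\label{seal}
For every large $W$ there is $\delta>0$ with the following property. Let $X$ be admissible, let $P$ be a block, and let $Y$ be a crystal of orientation $\alpha$. Suppose that the disc of radius $2W^2$ concentric with $P$ lies in $D$, and that the points of $X$ in it are interior and have $e\le\delta$. Suppose also that $|u_X-\alpha|\le\delta$ somewhere in $P$. Then there is a set, admissible near $P$, that equals $X$ in the lower quarter of $P$, equals $Y$ in the upper quarter, and has total energy at most $CW$ in $P$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{local}(ii), passing from neighbor to neighbor. If $\delta$ is small, then in the concentric disc of radius $W^2$ the set $X$ is obtained from a crystal of orientation $\alpha$ by displacements at most $1/W$. That crystal is a translate of $Y$. So the points of $X$ there can be labeled $x_y$, $y\in Y$, with $|x_y-y-b|\le1/W$ for a fixed vector $b$ with $|b|\le1$.

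Let $\chi$ depend only on the height, with $\chi=1$ below the middle third of $P$, $\chi=0$ above it, and $|\nabla\chi|\le3/W$. Take the points $y+\chi(y)(x_y-y)$. Near each of them, the new set is obtained from a translate of $Y$ by displacements at most $C/W$. By Lemma~\ref{local}(iii), each of the $O(W^3)$ points in $P$ has energy at most $C/W^2$.
\end{proof}

\begin{proposition}\label{upper}
Let $v$ be a polycrystal and $\eps>0$. For all large $L$ there are sets $X_L$, admissible in $L\bar\Omega$, with
\[
\limsup_{L\to\infty}\EE_L(X_L)/L\le\GG(v)+\eps .
\]
In each dilated triangle of the triangulation, outside a bounded distance from its boundary, $X_L$ coincides with a crystal of orientation $v$. If $\bar B_1\subset\Omega$, the energy of the points in $B_L$ is at most $L\big(\int_{J_v\cap\bar B_1}g\,d\HH+\eps+o(1)\big)$.
\end{proposition}

\begin{proof}
Fix a crystal of orientation $v$ in each triangle. Consider an edge between crystals $Y^+$ and $Y^-$ of orientations $\alpha$ and $\beta$, and use coordinates in which its normal $\nu$ is vertical. Fix a small $\eta>0$, then $W\ge1/\eta$, and then $\delta$ from Lemma~\ref{seal}. Take a sequence $X_j,\ell_j$ as in Definition~\ref{tension} whose energy in $B_{\ell_j}$ is at most $2\ell_j(g(\alpha,\beta,\nu)+\eta)$. Write $\ell=\ell_j$ and consider the thin rectangle
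\[
\Pi:=\{|y_1|<(1-5\eta)\ell,\ |y_2|<3\eta\ell\}\subset B_\ell .
\]
Divide the band $\Pi\cap\{\eta\ell<y_2<2\eta\ell\}$ into rows of blocks. The number of blocks is of order $\ell^2$. Only $O(\ell)$ points of $X_j\cap B_\ell$ have $e>\delta$, and the part of the band where $|u_{X_j}-\alpha|>\delta$ has area $o(\ell^2)$. So for large $j$ there is a row in which all but a fraction $\eta$ of the blocks satisfy the hypotheses of Lemma~\ref{seal}. Choose a row in the lower half in the same way, and fix such a $j$.

Now place translates of $\Pi$ side by side along the dilated edge, leaving out a bounded length at its ends. In each translate use the translated set $X_j$ between the two rows, $Y^+$ above them and $Y^-$ below them. In the good blocks use Lemma~\ref{seal}, which applies whatever the position of $Y^\pm$. Fill the rest of the two rows with $Y^\pm$. Make cuts along the vertical sides of the good blocks, around the rest of the two rows, and along the vertical sides of $\Pi$.

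The good blocks and their cuts cost at most $C\ell/W$, and the other cuts cost at most $C\eta\ell$. The discarded points of $X_j\cap B_\ell$ had nonnegative energy, and points inside a crystal have zero energy. Hence the cost per unit length of the edge is at most $g(\alpha,\beta,\nu)+C\eta$.

For an edge on $\partial\Omega$, use the upper half of $\Pi$ and a sequence for $g_0$. Discarded points can now have negative energy, but only those within $R$ of the wall, and there are at most $C\eta\ell$ of these. The cost per unit length is at most $g_0(\alpha,\nu)+C\eta$. In a bounded neighborhood of each vertex of the triangulation, delete all points and complete, at cost $O(1)$. For small $\eta$, all the claims follow from \eqref{sum}.
\end{proof}

Let now $L=\sqrt{k/|\Omega|}$. The sets just constructed have $k+O(L)$ points, and we must correct this number. In a square of side $l=L^{3/4}$ well inside one triangle, replace the crystal by a dilated crystal, and cut along the boundary of the square. A density $1+O(L/l^2)$ can be chosen so that the total number of points lies between $k-Cl$ and $k$. By Lemma~\ref{local}(iii), the energy changes by $O(l+L^2/l^2)=o(L)$. From \eqref{scale} we obtain
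\begin{equation}\label{limsup}
\limsup_{k\to\infty}\frac{L^{p+2}m_k(\Omega)-\theta k}L\le\inf\GG .
\end{equation}

\subsection{The $\liminf$ inequality}

The limit $u$ may have a jump set of infinite length. To approximate it by polycrystals we need to control the cost of its small jumps. Let
\[
\bar g(\alpha,\beta):=\sup_\nu g(\alpha,\beta,\nu).
\]

\begin{lemma}\label{metric}
The function $\bar g$ is a continuous, rotation invariant pseudometric on $\Sone$, and $\bar g(\alpha,\beta)\le2g(\alpha,\beta,\nu)$ for every $\nu$.
\end{lemma}

\begin{proof}
Symmetry and rotation invariance follow from the definition. Suppose that polycrystals $v_m$ in a square containing $\bar B_1$ converge in $L^1(B_1)$ to the step function with data $(\alpha,\beta,\nu')$. Proposition~\ref{upper} and a diagonal argument give
\[
2g(\alpha,\beta,\nu')\le\liminf_m\int_{J_{v_m}\cap\bar B_1}g\,d\HH .
\]
Inserting a thin strip of a third orientation proves the triangle inequality. Next, any $\nu'$ lies between two consecutive directions $e^{il\pi/3}\nu$. Approximate the interface by a fine zigzag with these two normals. Its length increases by a factor at most $2/\sqrt3$, so \eqref{six} gives $g(\alpha,\beta,\nu')\le2g(\alpha,\beta,\nu)$.

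Finally, let $|\alpha-\beta|\le\delta$, with $\delta$ as in Lemma~\ref{seal}. Joining two crystals along one row of blocks, with cuts along the vertical sides, shows that $\bar g(\alpha,\beta)\le C/W$. With the triangle inequality, this gives continuity.
\end{proof}

\begin{proposition}\label{lower}
The limit $\mu$ of Section~\ref{s4} satisfies $\mu(\bar\Omega)\ge\inf\GG$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{blow} and~\ref{metric}, the upper $1$-dimensional density of $\mu$ is at least $\bar g(u^+,u^-)/2$ at $\HH$-a.e.\ point of $J_u$. The density estimate \cite[Theorem~2.56]{AFP} then gives $\int_{J_u}\bar g(u^+,u^-)\,d\HH<\infty$. Extend $u$ by $1$ outside $\Omega$. It remains a pure jump function, and $\omega:=\bar g(u^+,u^-)\,\HH\res J_u$ is a finite measure on $\R^2$.

On almost every line parallel to a coordinate vector $\mathbf e$, the restriction of $u$ is a pure jump function. So the quotient of two of its values is the absolutely convergent product of the quotients at the jumps between them. By Lemma~\ref{metric}, $\bar g(u(y),u(y+h\mathbf e))$ is at most the sum of $\bar g$ over these jumps. Integrating, we get for every Borel set $A$
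\begin{equation}\label{shift}
\int_A\bar g\big(u(y),u(y+h\mathbf e)\big)\,dy\le h\,\omega\big((A)_{2h}\big).
\end{equation}

Fix $\eps>0$. Let $\Xi$ be the union of $\partial\Omega$ and of the jump points at which $|u^+-u^-|$ exceeds a positive threshold, chosen so that $\omega(\R^2\setminus\Xi)\le\eps$. Then $\Xi$ is rectifiable and $\HH(\Xi)<\infty$. For $\HH$-a.e.\ $x\in\Xi$, with normal $\nu$, let $u_x$ be the blow-up of $u|_\Omega$ at $x$. It is a step function across the line through $x$ normal to $\nu$, or a constant if $x\in\partial\Omega$. Put
\[
Q_t(x):=\{y:|(y-x)\cdot\nu|+|(y-x)\cdot\nu^\perp|<t\}\subset B_t(x).
\]
Fix $\eta>0$. For $\HH$-a.e.\ $x\in\Xi$ and all small regular $r$, the set $B_r(x)\cap\Omega$ is a disc or a half-disc, and
\begin{gather*}
2r\,g_x\le\mu(B_r(x))+\eta r,\qquad
\int_{B_r(x)\cap\Omega}\bar g(u,u_x)<\eta^2r^2,\\
\HH(\Xi\cap B_r(x))\ge r,\qquad
\HH\big(\Xi\cap\bar B_r(x)\setminus Q_{(1-\eta)r}(x)\big)\le3\eta r .
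\end{gather*}
Here we use Lemma~\ref{blow}, the continuity of $\bar g$, and the approximate tangent line of $\Xi$. By the Vitali--Besicovitch theorem, finitely many disjoint discs $\bar B_{r_i}(x_i)$ of this kind cover $\Xi$ up to length $\eta$. They satisfy $\sum_ir_i\le\HH(\Xi)$. So the compact set $A:=\bar\Omega\setminus\bigcup_iQ_{(1-\eta)r_i}(x_i)$ has
\[
\omega(A)+\HH(A\cap\partial\Omega)\le\eps+C_\Xi\eta .
\]

Take a square grid of mesh $h$, and let $u_h$ be equal on each square to the value of $u$ at its center. Average over the translations of the grid. By \eqref{shift}, the mean of $\int_{J_{u_h}\cap A}\bar g\,d\HH$ is at most $2\omega((A)_{4h})$, which tends to $2\omega(A)$ as $h\to0$. The mean of $\|u_h-u\|_{L^1}$ tends to $0$. We can therefore choose a grid for which
\[
\int_{J_{u_h}\cap A}\bar g\,d\HH\le C\eps+C_\Xi\eta,\qquad
\int_{B_{r_i}(x_i)\cap\Omega}\bar g(u_h,u_{x_i})\le\eta^2r_i^2\quad\text{for all }i .
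\]
By Fubini's theorem there are $t_i\in((1-\eta)r_i,r_i)$ with
\[
\int_{\partial Q_{t_i}(x_i)\cap\Omega}\bar g(u_h,u_{x_i})\,d\HH\le C\eta r_i .
\]
Let $v:=u_{x_i}$ in $Q_{t_i}(x_i)\cap\Omega$, and $v:=u_h$ in the rest of $\Omega$. This is a polycrystal, and
\[
\GG(v)\le\sum_i2t_i\,g_{x_i}+C\eps+C_\Xi\eta
\le\sum_i\mu(\bar B_{r_i}(x_i))+C\eps+C_\Xi\eta .
\]
By \eqref{mu}, the last sum is at most $\mu(\bar\Omega)+C\eta$. Let $\eta\to0$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th}]
Choose a sequence of values of $k$ along which the quotient in \eqref{limsup} tends to its lower limit. Let $X_j$ be the admissible sets obtained from the minimizers by Lemma~\ref{delone}. By \eqref{scale} and \eqref{limsup}, they satisfy the assumptions of Section~\ref{s4}. By \eqref{mu}, the lower limit equals $\mu(\bar\Omega)$, which is at least $\inf\GG$ by Proposition~\ref{lower}. So the quotient converges to $\inf\GG$, and this is \eqref{main}.
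\end{proof}

\appendix
\section{A moment inequality for one side of a cell}

The following lemma is a form of Fejes T\'oth's inequality \cite{FT} for a single side. We include a proof because we need the nondegeneracy of the minimum.

Let $I$ be a segment on a line at distance $h>0$ from the origin, and let $T_I$ be the convex hull of $I$ and the origin. Measure polar angles from the perpendicular to the line, and let $[t_0-\tau,t_0+\tau]$ be the range of angles of $I$. The sides of $H$ have $(\tau,h,t_0)=(\pi/6,h_0,0)$, where $h_0$ is the inradius of $H$.

\begin{lemma}\label{edge}
There are $\kappa>0$ and $\kappa'\in\R$, with $6\kappa+\pi\kappa'=\lambda$, such that
\[
\Psi(I):=\int_{T_I}(|y|^p-a)\,dy+\kappa+\kappa'\tau\ge0
\]
for all $I$. Equality holds only at $(\tau,h,t_0)=(\pi/6,h_0,0)$, and there the Hessian of $\Psi$ is positive definite. Consequently, a convex $m$-gon $V$ with the origin in its interior satisfies
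\begin{equation}\label{cell}
\int_V(|y|^p-a)\,dy+\lambda+\kappa(m-6)=\sum_{I\text{ side of }V}\Psi(I)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let the endpoints of $I$ be $\rho_1n_1$ and $\rho_2n_2$, with $n_1,n_2$ unit vectors, and put $q=\rho_1/\rho_2$. For $s\in[0,1]$, the rays in the directions $(1\pm s)n_1+(1\mp s)n_2$ bound a sector of half-angle $\arctan(s\tan\tau)$. This sector cuts from $I$, and hence from $T_I$, the fraction
\[
\frac{1+s}{1+s+(1-s)q}-\frac{1-s}{1-s+(1+s)q}
=\frac{4sq}{4q+(1-s^2)(1-q)^2}\le s .
\]
Outside the sector we bound $T_I\cap B_r$ by circular sectors, and obtain
\begin{equation}\label{sector}
|T_I\cap B_r|\le s|T_I|+r^2\big(\tau-\arctan(s\tan\tau)\big).
\end{equation}
For $\tau>0$ and $0<s<1$, equality forces $q=1$.

Let $s(r)$ be the fraction of a side of $H$ that lies in $B_r$. With $s=s(r)$, equality holds in \eqref{sector} for the sides of $H$ and all $r$. The integral $\int_0^\infty(1-s(r))\,pr^{p-1}dr$ is the mean of $|y|^p$ over $\partial H$, which equals $a$. Since $\int_{T_I}|y|^p=\int_0^\infty|T_I\setminus B_r|\,pr^{p-1}dr$, we get
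\begin{gather*}
\int_{T_I}(|y|^p-a)\,dy\ge-\Phi(\tau),\\
\Phi(\tau):=\int_0^\infty r^2\big(\tau-\arctan(s(r)\tan\tau)\big)\,pr^{p-1}dr .
\end{gather*}
The equality case gives $\Phi(\pi/6)=(a-\theta)/6=\lambda/6$. The derivative of $\arctan(s\tan\tau)$ in $\tau$ is $s/(1-(1-s^2)\sin^2\tau)$. So $\Phi''<0$ on $(0,\pi/2)$, and $\Phi(0)=0$. Let $\kappa+\kappa'\tau$ be the tangent line to $\Phi$ at $\pi/6$. Then $\kappa>0$, $6\kappa+\pi\kappa'=\lambda$, and
\begin{equation}\label{tau}
\Psi(I)\ge\kappa+\kappa'\tau-\Phi(\tau)\ge c\,(\tau-\pi/6)^2 .
\end{equation}

If $\Psi(I)=0$, then $\tau=\pi/6$ and $q=1$, that is, $t_0=0$. For such segments, with $\xi=h/h_0$,
\[
6\Psi=\theta\xi^{p+2}-a\xi^2+\lambda .
\]
This vanishes only at $\xi=1$, where its second derivative is $p(p+2)\theta>0$. Next,
\[
\Psi=\int_{t_0-\tau}^{t_0+\tau}f(h/\cos t)\,dt+\kappa+\kappa'\tau,
\qquad f(\rho):=\frac{\rho^{p+2}}{p+2}-\frac{a\rho^2}2 .
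\]
This is even in $t_0$, so $\partial_h\partial_{t_0}\Psi=0$ at the minimum. There $\partial_{t_0}^2\Psi$ is a positive multiple of $f'(\rho_0)=\rho_0(\rho_0^p-a)$, where $\rho_0$ is the circumradius of $H$. This is positive, because $a$ is the mean of $|y|^p$ over $\partial H$. Thus the Hessian is positive definite on the plane $d\tau=0$. By \eqref{tau} it is positive on every vector outside that plane. Finally, \eqref{cell} follows because the half-angles of the sides of $V$ add up to $\pi$.
\end{proof}

\end{document}
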